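\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\reg}{\mathrm{reg}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}

\title{Torsion Forms, Whitehead Graphs and Measure Preserving Words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that a word in a free group which induces the uniform distribution on $PSL_2(2^e)$ for every $e$ is primitive. The same holds for $PSL_n(q)$ with $n$ and the characteristic fixed arbitrarily, for every other untwisted Lie type, and for prime fields. There is also a version for free factors. This answers a question of Puder and Parzanchevski. A global formula expresses a $p$-adic limit of point counts in terms of the multiples of the Reidemeister torsion that are fixed by the Cartier operator. A local computation at infinity produces such a multiple from the Whitehead graph of the word.
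\end{abstract}

\maketitle

\section{Introduction}

The position of a word in a free group is reflected in the statistics of its values in finite groups. A word $w\in F_k$ is {\em primitive} if it belongs to a basis. It is {\em measure preserving} on a finite group $\Gamma$ if all fibers of the evaluation map $w:\Gamma^k\rightarrow \Gamma$ have the same size. Primitive words are measure preserving on every finite group. The converse was proved for $k=2$ by Puder \cite{P}, and in general by Puder and Parzanchevski \cite{PP}, who showed that it is enough to test $w$ on the symmetric groups. Other proofs of the converse are due to Wilton \cite{Wi} and to Garrido and Jaikin-Zapirain \cite{GJ}.

One of the problems that close \cite{PP} asks whether other families of finite groups, such as $PSL_n(q)$, can replace the symmetric groups. Ernst-West, Puder and Seidel \cite{EPS} developed the method of \cite{PP} for $GL_n(q)$ with $q$ fixed and $n\rightarrow\infty$, and obtained the characterization for words in two letters. These arguments use groups whose degree is large compared with the length of $w$.

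For groups of fixed rank the results have concerned approximate equidistribution \cite{GS,BaK,LST}, which does not single out primitive words. For instance, the relator $x^2y^{-3}$ of the trefoil group is asymptotically uniform on finite simple groups \cite{LST}.

In this paper we show that any one Chevalley group suffices. Fix $n\geq 2$ and a prime $p$. If $w$ is not primitive, then it fails to be measure preserving on $PSL_n(p^e)$ for all sufficiently divisible $e$. Nor can it be measure preserving on $PSL_n(p)$ for a set of primes $p$ of density one. The same is true in every untwisted Lie type (Theorem \ref{primitive}), and for tuples of words that are not part of a basis (Theorem \ref{factors}). Both statements come from a more precise one: the $p$-adic size of a single probability determines the least rank of a free factor containing $w$ (Theorem \ref{rank}). To our knowledge these results are new for every family of bounded rank. The proof does not use the theorem of \cite{PP}.

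The approach has a parallel in the work of Frohman and Kania-Bartoszynska on Dubois' torsion \cite{FKB}. They cut a representation variety out of $SU(2)^k$ by inserting the relators into an approximate delta function. They identify a limit of the resulting integrals with integration against the Reidemeister torsion, and use the nonvanishing of torsion to detect the $A$-polynomial. We carry out a similar comparison over finite fields. There the delta function is exact, the limit is $p$-adic, and the Cartier operator plays the part of integration. The outcome is a formula
\begin{equation}\label{intro}
\lim_{q\rightarrow 0}\ \#\{x\in G(\bF_q)^k \mid w(x)\in T^{\reg}\}
=\pm\dim_{\bF_p}\{f \mid C(f\tau)=f\tau\}.
\end{equation}
Here $T^{\reg}$ is the regular part of a split maximal torus of $G$, $\tau$ is the torsion form on the variety $w^{-1}(T^{\reg})$, $f$ is a regular function on that variety, and $C$ is the Cartier operator.

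Formula (\ref{intro}) follows quickly from the congruences for zeta functions of Katz \cite{Ka} and Anderson \cite{An}. The new point is that its right hand side is nonzero whenever $w$ lies in no proper free factor. To see this we let all the letters go to infinity in the wonderful compactification, which was applied to free group character varieties in \cite{BLR}. In the limit one finds configurations of flags indexed by the Whitehead graph of $w$. These carry a logarithmic volume form if the graph is connected and has no cut vertex.

Section 2 recalls word measures and Whitehead graphs. Section 3 defines the torsion form and derives the global formula. Section 4 contains the computation at infinity, and section 5 draws the conclusions about words. The trefoil relator serves as a running example.

\section{Word measures on Chevalley groups}
This section introduces the probability that we will study, and computes it in one case.

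\subsection{The variety of a word}
The {\em $w$-measure} on a finite group $\Gamma$ is the image of the uniform measure on $\Gamma^k$ under $w$. Automorphisms of $F_k$ permute $\Gamma^k=\operatorname{Hom}(F_k,\Gamma)$, so this measure depends only on the automorphic orbit of $w$. It is also unchanged if $F_k$ is replaced by a free factor containing $w$.

Let $m(w)$ be the least rank of a free factor containing $w$. Thus $m(w)=0$ only for the trivial word, and $m(w)=1$ exactly for the nontrivial powers of primitive words. We say that $w$ {\em fills} $F_k$ if $m(w)=k$.

Let $G$ be a Chevalley group, meaning a nontrivial split semisimple group scheme over $\bZ$. Denote its center by $Z$. Choose a split maximal torus $T$, of rank $r$, and opposite Borel subgroups $B^{\pm}=TU^{\pm}$. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, $\nu$ the number of positive roots, and $\rho$ half their sum. Put
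\begin{equation}
\Gamma(q)=G(\bF_q)/Z(\bF_q).
\end{equation}
For $G=SL_n$ this is $PSL_n(q)$. Every finite simple group of untwisted Lie type has this form. The orders of $G(\bF_q)$ and $\Gamma(q)$ are divisible by $q$.

Let $T^{\reg}\subset T$ be the open set on which no root takes the value $1$. Define
\begin{equation}
Y_w=\{x\in G^k\mid w(x)\in T^{\reg}\},\qquad
P_w(q)=\frac{\#Y_w(\bF_q)}{|G(\bF_q)|^k}.
\end{equation}
Since $T^{\reg}$ is stable under multiplication by $Z$, the number $P_w(q)$ is the $w$-measure of a subset of $\Gamma(q)$ that does not depend on $w$. Automorphic words have isomorphic varieties $Y_w$.

\subsection{The Whitehead graph}
Let $w=a_1a_2\cdots a_L$ be cyclically reduced, with each $a_j$ one of the $2k$ letters $x_i^{\pm1}$. The {\em Whitehead graph} $\Wh(w)$ has these $2k$ letters as vertices, and an edge from $a_j^{-1}$ to $a_{j+1}$ for each $j$ modulo $L$. It has no loops. Call the edge from $a_L^{-1}$ to $a_1$ the {\em closing edge}, and call the others {\em inner edges}. The following lemma goes back to Whitehead \cite{Wh}.

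\begin{lemma}\label{whitehead}
If $w$ fills $F_k$ and is shortest in its automorphic orbit, then $\Wh(w)$ is connected and has no cut vertex.
\end{lemma}

\proof Let $A$ be a set of vertices with $a\in A$ and $a^{-1}\notin A$. Let $c(A)$ be the number of edges between $A$ and its complement. The Whitehead automorphism $(A,a)$ changes the cyclic length of $w$ by $c(A)-\deg a$ \cite[Proposition I.4.16]{LS}. Hence $c(A)\geq \deg a$. Also $\deg a>0$, since every generator occurs in $w$.

If the component of $a$ missed $a^{-1}$, we could take it for $A$ and get $c(A)=0$. So each component is closed under inversion. Consecutive letters of $w$ then lie in the same component, and the graph is connected.

If $a$ were a cut vertex, let $A$ consist of $a$ and a component of $\Wh(w)-a$ that misses $a^{-1}$. Every edge leaving $A$ is incident to $a$, and some edge at $a$ stays in $A$. This gives $c(A)<\deg a$, a contradiction. \qed

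\subsection{An example}\label{example}
Take $w=x^2y^{-3}$ and $G=SL_2$, and let $q$ be a power of $4$. Write $\Gamma=SL_2(q)$. By Frobenius' formula the number of solutions of $w=t$ is
\begin{equation}
|\Gamma|\sum_{\chi}\frac{\epsilon_2(\chi)\epsilon_3(\chi)}{\chi(1)}\chi(t),
\qquad \epsilon_j(\chi)=\frac{1}{|\Gamma|}\sum_{g\in\Gamma}\chi(g^j),
\end{equation}
where $\chi$ runs over the irreducible characters, all of which are real.

For $t\in T^{\reg}$ only the trivial, Steinberg and principal series characters contribute. For all of these $\epsilon_2=\epsilon_3=1$, except that $\epsilon_3=2$ for the one induced from a cubic character $\omega$ of $\bF_q^*$. The count is therefore
\begin{equation}
(q^3-q)\left(1+\frac1q+\frac{\omega(t)+\omega(t)^{-1}-1}{q+1}\right).
\end{equation}
Summing over the $q-2$ regular elements $t$ gives
\begin{equation}\label{trefoil}
\#Y_w(\bF_q)=(q-1)(q^3-q^2-3q-2).
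\end{equation}
A primitive word gives $(q-1)(q^3-q^2-2q)$. The ratio of the two answers is close to $1$ as a real number, but only the second answer is divisible by $q$. This is the phenomenon that holds in general.

\section{Torsion in characteristic $p$}
The aim of this section is to prove (\ref{intro}). Until section 5 we fix a prime $p$, and varieties are taken over $\bK=\overline{\bF}_p$ unless a finite field is named.

\subsection{The torsion form}
Let $x\in Y_w$ and $t=w(x)$. Identify the tangent spaces of $G$ with its Lie algebra $\fg$ by right translation, and let $\mathfrak t$ be the Lie algebra of $T$. The derivative of $w$ at $x$ is the Fox Jacobian
\begin{equation}
(\xi_1,\ldots,\xi_k)\mapsto \sum_i \Ad\left(\frac{\partial w}{\partial x_i}\right)\xi_i .
\end{equation}
It sends the coboundary $\xi_i=(1-\Ad x_i)\xi$ to $(1-\Ad t)\xi$. Since $1-\Ad t$ is invertible on every root space, $w$ is transverse to $T^{\reg}$. Hence $Y_w$ is a smooth affine variety of pure dimension $k\dim G-2\nu$, and the sequence
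\begin{equation}\label{sequence}
0\rightarrow T_xY_w\rightarrow \fg^k\rightarrow \fg/\mathfrak t\rightarrow 0
\end{equation}
is exact.

Fix volume elements on $\fg$ and $\mathfrak t$ defined over $\bF_p$. The torsion of (\ref{sequence}) is then a nowhere vanishing form $\tau$ of top degree on $Y_w$. It is the invariant volume of $G^k$ divided by the Jacobian of the word map, as in \cite{FKB}. The regular forms of top degree on $Y_w$ are the multiples $f\tau$ with $f\in\bK[Y_w]$.

\subsection{The Cartier operator}
From now on a {\em form} is a differential form of top degree on a smooth variety. The Cartier operator $C$ acts on rational forms, and depends only on the function field \cite[\S 1.3]{BK}. It is additive and satisfies $C(f^p\eta)=fC(\eta)$. In \'etale coordinates $y_1,\ldots,y_n$ it is given by
\begin{equation}\label{cartier}
C\left(y^{b}\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_n}{y_n}\right)
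=y^{b/p}\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_n}{y_n},
\end{equation}
where $b\in\bZ^n$, and the right hand side is $0$ unless $p$ divides $b$.

The following properties are read off from (\ref{cartier}). The operator preserves regular forms, commutes with \'etale pullback, and is multiplicative on products of varieties. It preserves forms with simple poles along a normal crossing divisor, and commutes with their residues. It strictly lowers the order of any multiple pole, so a form with $C\eta=\eta$ has at most simple poles.

\begin{defi} For a smooth affine variety $Y$ of pure dimension, let $d(Y)$ be the dimension over $\bF_p$ of the space of regular forms on $Y$ fixed by $C$. Let $M(Y)$ be the span of these forms over $\bK$.
\end{defi}

Suppose that $Y$ has dimension $n$ and is defined over $\bF_{q_0}$, where $q_0=p^{e_0}$. Then $C^{e_0}$ acts linearly on the regular forms defined over $\bF_{q_0}$. We use Anderson's trace formula \cite{An}, see also \cite[Chapter 8]{BP}. It states that there is a finite dimensional subspace $W$, stable under $C^{e_0}$, into which every regular form is carried by some power of $C^{e_0}$, and that the zeta function of $Y$ satisfies
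\begin{equation}\label{anderson}
Z(Y,s)\equiv \det\left(1-sC^{e_0}\mid W\right)^{(-1)^{n+1}}\pmod p .
\end{equation}

A finite dimensional $\bK$-vector space with a $p^{-1}$-linear operator is the sum of a nilpotent part and a part with a basis of fixed vectors. Apply this to the sum of the spaces $C^j(W\otimes\bK)$ for $0\leq j<e_0$. We find that
\begin{equation}\label{degree}
d(Y)=\dim_{\bK}M(Y)=\deg\det\left(1-sC^{e_0}\mid W\right),
\end{equation}
and that every regular form $\eta$ has $C^j\eta\in M(Y)$ for large $j$.

\begin{lemma}\label{residue}
Let $\overline Y$ be a smooth affine variety of pure dimension. Let $D$ be a union of smooth divisors $D_1,\ldots,D_h$ meeting transversely, and let $K=D_1\cap\cdots\cap D_h$. Then $d(\overline Y-D)\geq d(K)$.
\end{lemma}

\proof Both $\overline Y-D$ and $K$ are smooth and affine. By adjunction the restriction of $\omega_{\overline Y}(D)$ to $K$ is $\omega_K$. Since $\overline Y$ is affine, the iterated residue
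\begin{equation}
H^0(\overline Y,\omega_{\overline Y}(D))\rightarrow H^0(K,\omega_K)
\end{equation}
is onto. Lift a fixed form $\eta$ on $K$ to $\tilde\eta$. For large $j$ the form $C^j\tilde\eta$ lies in $M(\overline Y-D)$, has at most simple poles along $D$, and has residue $C^j\eta=\eta$. So the image of a subspace of $M(\overline Y-D)$ under a $\bK$-linear map contains $M(K)$. \qed

\subsection{The limit}
Let $N(q)$ be a rational number depending on $q=p^e$. We write $\lim_{q\rightarrow0}N(q)=N$ if, for every $p$-adic neighborhood of $N$, there is an $e_1$ such that $N(p^e)$ lies in that neighborhood whenever $e_1$ divides $e$.

\begin{theorem}[Global Formula]\label{global}
If $Y$ is a smooth affine variety of pure dimension $n$ over a finite field of characteristic $p$, then
\begin{equation}
\lim_{q\rightarrow 0}\#Y(\bF_q)=(-1)^n d(Y).
\end{equation}
In particular (\ref{intro}) holds, with sign $(-1)^{kr}$.
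\end{theorem}

\proof By Dwork's theorem \cite{Dw} the zeta function over $\bF_{q_0}$ is rational. Since its power series has integer coefficients and constant term $1$,
\begin{equation}
Z(Y,s)=\prod_j(1-\lambda_js)^{-m_j},\qquad \#Y(\bF_{q_0^e})=\sum_j m_j\lambda_j^e,
\end{equation}
for finitely many algebraic integers $\lambda_j$ and integers $m_j$.

Embed the $\lambda_j$ in $\overline{\mathbb Q}_p$. As $e$ becomes divisible, $\lambda_j^e$ tends to $1$ if $\lambda_j$ is a unit and to $0$ otherwise. The limit is thus the sum $S$ of the $m_j$ over the units. The reduction of $Z(Y,s)$ modulo the maximal ideal is a rational function of degree $-S$. By (\ref{anderson}) and (\ref{degree}) that degree is $(-1)^{n+1}d(Y)$. \qed

\section{A local computation at infinity}
In this section we find a fixed form on $Y_w$. We enlarge $Y_w$ to an affine variety with normal crossing boundary, identify the deepest stratum of the boundary, and write down a fixed form there.

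Until Theorem \ref{local} we assume that $G$ is adjoint, that $w=a_1\cdots a_L$ is cyclically reduced, and that $\Wh(w)$ is connected and has no cut vertex. In particular the number $n_i$ of occurrences of $x_i^{\pm1}$ in $w$ is positive.

\subsection{The wonderful compactification}
Let $\cB$ be the variety of Borel subgroups of $G$. The wonderful compactification $X$ was constructed in \cite{DP}, and in positive characteristic in \cite{St}. We use the following facts, for which see \cite[\S 6.1]{BK}.

\begin{itemize}
\item $X$ is a smooth projective variety containing $G$ as a dense open set. The action $(g,h)x=gxh^{-1}$ of $G\times G$ extends to it.
\item The boundary $X-G$ consists of $r$ smooth irreducible divisors meeting transversely. Their intersection is an orbit $O\cong \cB\times\cB$.
\item Embed $T$ in $\overline T=\mathbb{A}^r$ by the coordinates $z_i=\alpha_i^{-1}$. Multiplication extends to an isomorphism from $U^-\times\overline T\times U^+$ onto an open set $X_0\subset X$ whose translates cover $X$. The boundary divisors meet $X_0$ in the sets $z_i=0$. The origin $0\in\overline T$ is the point $(B^+,B^-)$ of $O$.
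\end{itemize}

Let $V$ be the simple module of highest weight $\rho$ for the simply connected cover $\tilde G$ of $G$. It is self dual, so it has a nondegenerate invariant bilinear form $\langle\ ,\ \rangle$, which is symmetric or skew. The adjoint $A\mapsto A^{\dagger}$ with respect to this form is a linear map of $\End V$, and $g^\dagger=g^{-1}$ for $g\in\tilde G$.

Each $B\in\cB$ stabilizes a unique line in $V$. Let $v_B$ span it, and write $v_\pm=v_{B^\pm}$. Since $\rho$ is regular the line determines $B$. By the Bruhat decomposition,
\begin{equation}\label{opposite}
\langle v_B,v_{B'}\rangle\neq0 \quad\text{if and only if $B$ and $B'$ are opposite.}
\end{equation}
Define a rank one operator $R(B,B')$ and a linear function $f$ on $\End V$ by
\begin{equation}
R(B,B')v=\langle v_{B'},v\rangle v_B,\qquad f(A)=\langle v_-,Av_+\rangle.
\end{equation}
The next lemma is standard.

\begin{lemma}\label{phi}
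The map $G\rightarrow\bP(\End V)$ extends to a finite morphism $\phi$ on $X$. We have $\phi^{-1}\{f\neq0\}=X_0$, and $\phi(B,B')=[R(B,B')]$ on $O$.
\end{lemma}

\proof For $z\in\overline T$, let $E(z)$ act on the weight space of weight $\rho-\sum b_i\alpha_i$ as the scalar $\prod z_i^{b_i}$. The formula
\begin{equation}\label{chart}
\phi(u_-zu_+)=[u_-E(z)u_+]
\end{equation}
extends the map to $X_0$, and translation extends it to $X$. Since $E(0)$ is a multiple of $R(B^+,B^-)$, equivariance gives the values on $O$.

By (\ref{chart}), $f$ does not vanish on $X_0$. By the Bruhat decomposition it vanishes on $G-X_0$. The complement of the affine open set $X_0$ has pure codimension one and contains no boundary divisor, so it is the closure of $G-X_0$. Hence $\phi^{-1}\{f\neq 0\}=X_0$.

It follows that every fiber of $\phi$ lies in a translate of $X_0$. The fibers are complete and affine, so $\phi$ is finite. \qed

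\subsection{Extending the word map}
Substitute $A_i\in\End V$ for $x_i$ and $A_i^\dagger$ for $x_i^{-1}$ in $w$. The result is a polynomial map $\widehat w:(\End V)^k\rightarrow \End V$, homogeneous of degree $n_i$ in $A_i$. Through $\phi$, the function $f\circ\widehat w$ becomes a section of the line bundle $\boxtimes_i\,\phi^*\mathcal O(n_i)$ on $X^k$. This bundle is ample, because $\phi$ is finite and every $n_i$ is positive. Therefore
\begin{equation}
\Omega=\{x\in X^k\mid f(\widehat w(x))\neq0\}
\end{equation}
is {\em affine}. It meets $G^k$ in $w^{-1}(U^-TU^+)$.

The word map extends to a morphism $w:\Omega\rightarrow X_0$. Indeed, the closure of its graph in $\Omega\times X$ lies in the set of pairs $(x,y)$ with $\phi(y)=[\widehat w(x)]$. So this closure is finite and birational over the smooth variety $\Omega$, and is the graph of a morphism. The image lies in $X_0$ by Lemma \ref{phi}.

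For each positive root $\alpha$ the function $\alpha^{-1}$ is a monomial on $\overline T$. Let $\overline T^{\reg}$ be the open set where none of these monomials equals $1$. It contains the origin. Put
\begin{equation}
\overline Y_w=\{x\in\Omega\mid w(x)\in\overline T^{\reg}\}.
\end{equation}
This is an affine variety, and its intersection with $G^k$ is $Y_w$.

Write the $i$-th coordinate of a point of $O^k$ as $(B_{x_i},B_{x_i^{-1}})$. A point of $O^k$ is then an assignment of a Borel subgroup $B_a$ to each vertex $a$ of $\Wh(w)$.

\begin{defi} The {\em corner} $K_w\subset O^k$ consists of the assignments such that $B_{a_1}=B^+$, $B_{a_L^{-1}}=B^-$, and the subgroups at the two ends of each inner edge are opposite.
\end{defi}

The corner is an open subset of $\cB^{2k-2}$.

\begin{prop}\label{corner}
The variety $\overline Y_w$ is smooth of pure dimension. The $kr$ boundary divisors of $X^k$ cut out on it smooth divisors that meet transversely, and their intersection is $K_w$.
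\end{prop}

\proof For $\xi\in\fg$, conjugation gives a vector field $\xi_X$ on $X$ and a vector field $\xi_{X^k}$ on $X^k$. The latter is tangent to every boundary divisor. The derivative of $w$ takes $\xi_{X^k}$ to $\xi_X$ on $\Omega\cap G^k$, and hence on all of $\Omega$.

We compute $\xi_X$ along $\overline T$ in the coordinates $U^-\times \overline T\times U^+$. Let $\alpha$ be a positive root. At $z\in T$ the vector $\xi z-z\xi$ is
\begin{equation}
\begin{array}{ll}
\left((1-\alpha^{-1}(z))\xi,\ 0,\ 0\right) &\text{if }\xi\in\fg_{-\alpha},\\[2pt]
\left(0,\ 0,\ (\alpha^{-1}(z)-1)\xi\right) &\text{if }\xi\in\fg_{\alpha}.
\end{array}
\end{equation}
These formulas persist on $\overline T$. So at each point of $\overline T^{\reg}$ the vectors $\xi_X$ span the normal space to $\overline T$. Thus $w$ is transverse to $\overline T^{\reg}$, and so is its restriction to any intersection of boundary divisors. This proves smoothness and transversality.

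In particular $\overline Y_w\cap O^k$ is reduced, and it remains to find its points. We have $R(B,B')^\dagger=\pm R(B',B)$, so the letter $a$ is replaced in $\widehat w$ by $\pm R(B_a,B_{a^{-1}})$. Multiplying these operators gives
\begin{equation}\label{product}
\widehat w(x)=\pm\prod_{j=1}^{L-1}\left\langle v_{B_{a_j^{-1}}},v_{B_{a_{j+1}}}\right\rangle\cdot R(B_{a_1},B_{a_L^{-1}}).
\end{equation}

Let $x\in \Omega\cap O^k$. By (\ref{opposite}) the ends of every inner edge carry opposite subgroups. Write $w(x)=u_-zu_+$. By (\ref{product}) the operator $E(z)$ has rank one. Each $\rho-\alpha_i$ is a weight of $V$, being a reflection of $\rho$, so $z=0$. Therefore $w(x)$ lies in $O$, and it equals $(B_{a_1},B_{a_L^{-1}})$. This point is in $\overline T^{\reg}$ exactly when it is $(B^+,B^-)$. Conversely, (\ref{product}) shows that $K_w\subset\Omega$. \qed

\subsection{A fixed form on the corner}
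The building block is the volume form on the flags opposite to two given flags. It underlies the usual Frobenius splitting of $\cB$ \cite[\S 2.3]{BK}. When the graph is a cycle, the product we form is the familiar logarithmic volume on polygons of flags, compare \cite{FG}.

Let $\mathcal L$ be the line bundle on $\cB$ dual to the bundle of lines $\bK v_B$. It is ample, and there is a $\tilde G$-equivariant isomorphism $\mathcal L^{-2}\cong\omega_{\cB}$. The pairing $\Delta(B,B')=\langle v_B,v_{B'}\rangle$ is an invariant section of $\mathcal L\boxtimes\mathcal L$. So
\begin{equation}
\theta(B;B',B'')=\frac{\Delta(B',B'')}{\Delta(B',B)\,\Delta(B,B'')}
\end{equation}
is a rational form in the variable $B$, depending on the parameters $B'$ and $B''$. It is invariant under the simultaneous action of $\tilde G$. Let $\theta_0=\theta(\,\cdot\,;B^+,B^-)$.

\begin{lemma}\label{theta}
The isomorphism $\mathcal L^{-2}\cong\omega_{\cB}$ can be scaled so that $C\theta_0=\theta_0$.
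\end{lemma}

\proof Let $Q\subset\cB$ be the affine open set of subgroups opposite to both $B^+$ and $B^-$. Let $w_0$ be the longest element of the Weyl group. The number $\#Q(\bF_q)$ is the coefficient of $T_{w_0}$ in $T_{w_0}^2$, computed in the Iwahori--Hecke algebra. For a simple reflection $s$,
\begin{equation}
T_sT_{w_0}=(q-1)T_{w_0}+qT_{sw_0}\equiv -T_{w_0}\pmod q.
\end{equation}
Hence $\#Q(\bF_q)\equiv(-1)^\nu$ modulo $q$, and Theorem \ref{global} gives $d(Q)=1$.

A nonzero fixed form on $Q$ has at most simple poles on $\cB$. The form $\theta_0$ has no zeros, and has a pole along every component of $\cB-Q$. The quotient of the fixed form by $\theta_0$ is therefore regular on $\cB$, hence constant. \qed

\begin{prop}\label{form} $d(K_w)\geq1$.
\end{prop}

\proof If $k=1$ the corner is a point and $d(K_w)=1$. In general we use an ear decomposition of $\Wh(w)$.

Start with the set $S=\{a_1,a_L^{-1}\}$. If $S$ is not the whole vertex set, choose an edge from some $c_0\in S$ to some $c_1\notin S$. Since $c_0$ is not a cut vertex, this edge extends to an embedded path $c_0,c_1,\ldots,c_h$ that ends at a vertex $c_h\in S-\{c_0\}$ and whose interior vertices are not in $S$. Call the path an {\em ear}, add its vertices to $S$, and repeat until $S$ contains every vertex. All edges of ears are inner edges.

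To the interior vertex $c_j$ of an ear attach the form $\theta(B_{c_j};B_{c_{j-1}},B_{c_h})$. Let $\eta$ be the product of all these forms, a rational form on $\cB^{2k-2}$. Along each ear the product telescopes:
\begin{equation}
\prod_{j=1}^{h-1}\theta(B_{c_j};B_{c_{j-1}},B_{c_h})
=\frac{\Delta(B_{c_0},B_{c_h})}{\prod_{j=1}^{h}\Delta(B_{c_{j-1}},B_{c_j})}.
\end{equation}
Every factor in the denominator belongs to an inner edge, so $\eta$ is regular on $K_w$.

Now order the vertices as they were added. The factor attached to a vertex $c$ is $\theta(B_c;B_a,B_b)$, where $a$ and $b$ are distinct earlier vertices. Over the function field of the earlier variables, $B_a$ and $B_b$ are opposite Borel subgroups. By the Bruhat decomposition there is an element $g_c$ of $\tilde G$ over that field carrying $(B^+,B^-)$ to $(B_a,B_b)$.

The substitution $B_c=g_c\cdot B'_c$ is a triangular birational change of variables on $\cB^{2k-2}$. By the invariance of $\theta$ it turns $\eta$ into $\pm\theta_0\boxtimes\cdots\boxtimes\theta_0$. Hence $\eta\neq0$, and $C\eta=\eta$ by Lemma \ref{theta}. \qed

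\begin{theorem}[Local Computation]\label{local}
Let $G$ be any Chevalley group and $p$ any prime. If $w$ is cyclically reduced and $\Wh(w)$ is connected without a cut vertex, then $d(Y_w)\geq1$. In particular $d(Y_w)\geq 1$ for every $w$ that fills $F_k$.
\end{theorem}

\proof For adjoint $G$, apply Lemma \ref{residue} to $\overline Y_w$ and use Propositions \ref{corner} and \ref{form}.

In general, over $\bF_p$ the map to the adjoint group factors as $G\rightarrow G'\rightarrow G/Z$, where $G'$ is the quotient by the infinitesimal part of $Z$. The second map is finite \'etale, and the variety $Y_w$ for $G'$ is the full preimage of the one for $G/Z$. So a nonzero fixed form pulls back to a nonzero fixed form. The first map is bijective on points over every finite field. So the varieties $Y_w$ for $G$ and $G'$ have the same point counts, and the same $d$ by Theorem \ref{global}.

The last assertion follows from Lemma \ref{whitehead}. \qed

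\subsection{Example continued}
For $SL_2$ we have $\cB=\bP^1$ and $\Delta(a,b)=a-b$, so that
\begin{equation}
\theta(c;a,b)=d\log\frac{c-b}{c-a}.
\end{equation}
The Whitehead graph of $x^2y^{-3}$ is the cycle $x,x^{-1},y^{-1},y$, with the edge from $y^{-1}$ to $y$ doubled. The closing edge joins $y$ to $x$. Put $B_x=\infty$, $B_y=0$, $B_{x^{-1}}=a$ and $B_{y^{-1}}=b$. Then
\begin{equation}
K_w=\{(a,b)\in\bP^1\times\bP^1\mid a\neq\infty,\ a\neq b,\ b\neq0\}.
\end{equation}
There is a single ear, and
\begin{equation}
\eta=\frac{da\wedge db}{(a-b)\,b}=d\log(a-b)\wedge d\log b .
\end{equation}
The corner has $q^2-q+1$ points, so $d(K_w)=1$. For $p=2$, equation (\ref{trefoil}) and Theorem \ref{global} give $d(Y_w)=2$, in agreement with Lemma \ref{residue}.

For a general word and $G=SL_2$, the points of the corner over $\bF_q$ are the proper colorings of $\Wh(w)$ in $q+1$ colors, with the colors at the ends of one edge prescribed. It follows that $d(K_w)$ is Crapo's beta invariant \cite{Cr} of the Whitehead graph.

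\section{Interpreting the global formula}
We now translate Theorems \ref{global} and \ref{local} into statements about word measures. Here $G$ is an arbitrary Chevalley group.

\subsection{The smallest free factor}

\begin{theorem}\label{rank}
For every nontrivial word $w$ and every prime $p$, the $p$-adic limit
\begin{equation}
\lim_{q\rightarrow0}\ |G(\bF_q)|^{m(w)}P_w(q)
\end{equation}
exists and is a nonzero integer.
\end{theorem}

\proof Replace $F_k$ by a free factor of rank $m(w)$ containing $w$. This does not change $P_w(q)$, and $w$ fills the new group. The expression under the limit is now $\#Y_w(\bF_q)$. Apply Theorems \ref{global} and \ref{local}. \qed

\begin{defi} A {\em test set} is a set of prime powers of one of two kinds:
\begin{itemize}
\item a set of powers $p^e$ of one prime, such that every positive integer divides one of the exponents $e$;
\item a set of primes of density one.
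\end{itemize}
\end{defi}

For the second kind we use a theorem of Serre \cite[Theorem 1.3]{Se}. If two schemes of finite type over $\bZ$ have the same number of points over $\bF_p$ for a set of primes of density one, then they have the same number of points over $\bF_{p^e}$ for all large $p$ and all $e\geq 1$.

\begin{prop}\label{same}
If two words $u$ and $w$ induce the same measure on $\Gamma(q)$ for all $q$ in a test set, then $m(u)=m(w)$.
\end{prop}

\proof By adding unused letters we may assume that both words lie in the same $F_k$. On the test set we have $P_u(q)=P_w(q)$. If the set is of the second kind, Serre's theorem applied to $Y_u$ and $Y_w$ gives this equality for all powers of a large prime. So in either case it holds on a test set of the first kind.

Suppose that $m(u)<m(w)$. Then $|G(\bF_q)|^{m(w)}P_u(q)$ tends to $0$. For $u\neq1$ this follows from Theorem \ref{rank}, since $q$ divides $|G(\bF_q)|$. For $u=1$ we have $P_u=0$. In both cases this contradicts Theorem \ref{rank} for $w$. \qed

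\subsection{Primitive words and free factors}

\begin{theorem}\label{primitive}
A word $w\in F_k$ is primitive if and only if it is measure preserving on $\Gamma(q)$ for all $q$ in some test set.
\end{theorem}

\proof Primitive words are measure preserving on every finite group. Conversely, suppose that $w$ induces the same measures as $x_1$ along a test set. Then $m(w)=1$ by Proposition \ref{same}, so $w$ is automorphic to $x_1^h$ for some $h\geq1$.

Suppose that a prime $\ell$ divides $h$. We claim that $\ell$ divides $|\Gamma(q)|$ for some $q$ in the test set. This is clear if the set consists of powers of $\ell$. Otherwise choose $b$ with $\ell^b$ larger than the order of $Z$. The test set contains some $q\equiv1$ modulo $\ell^b$, by Euler's theorem for the first kind and by Dirichlet's theorem for the second. Then $\ell$ divides the order of $T(\bF_q)/Z(\bF_q)$, which proves the claim.

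This $\Gamma(q)$ has an element of order $\ell$, so the map $g\mapsto g^h$ is not injective on it. That contradicts measure preservation. Hence $h=1$. \qed

For the extension to tuples we need one more result. An endomorphism of a free group of finite rank that takes every primitive element to a primitive element is an automorphism. This is due to Shpilrain \cite{Sh} and Ivanov \cite{Iv} in rank two, and to Lee \cite{Lee} in higher rank.

\begin{theorem}\label{factors}
Words $w_1,\ldots,w_h\in F_k$ form part of a basis if and only if, for all $q$ in some test set, all fibers of the map
\begin{equation}
(w_1,\ldots,w_h):\Gamma(q)^k\rightarrow\Gamma(q)^h
\end{equation}
have the same size.
\end{theorem}

\proof Necessity is clear. For sufficiency, define $\iota:F_h\rightarrow F_k$ by $\iota(x_i)=w_i$, and let $H$ be its image. For every $u\in F_h$, the words $u$ and $\iota(u)$ induce the same measures along the test set. So $m(\iota(u))=m(u)$ by Proposition \ref{same}. In particular $\iota$ is injective.

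The word $u=x_1^2\cdots x_h^2$ fills $F_h$. Indeed its Whitehead graph is a cycle, so $\#Y_u(\bF_q)$ has a nonzero limit by Theorems \ref{global} and \ref{local}. For a word in a proper free factor this count is divisible by $q$.

Hence $\iota(u)$ lies in a free factor $J$ of $F_k$ of rank $h$. By the Kurosh subgroup theorem $H\cap J$ is a free factor of $H$. It contains $\iota(u)$, which fills $H$, so $H\subset J$.

By Theorem \ref{primitive}, applied in $J$, the map $\iota:F_h\rightarrow J$ takes primitive elements to primitive elements. The two groups have the same rank, so $\iota$ is an isomorphism onto $J$. \qed

Some divisibility condition on the set of fields is unavoidable. The word $x^5$ is measure preserving on $PSL_2(p)$ for every prime $p\equiv\pm2$ modulo $5$, so an arbitrary infinite set of fields will not do. The theorems also do not extend to all twisted types, since $x^3$ is measure preserving on every Suzuki group.

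Puder and Parzanchevski also ask whether a single compact Lie group detects primitivity. That question is not settled here. Haar measure on $SU(2)$ records integrals of the torsion form over the real locus, while the point counts involve all the multiples $f\tau$. Lemma \ref{residue} depends on the freedom to choose $f$.

\end{document}
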